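\documentclass[envcountsame]{llncs}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[T1]{fontenc}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\mst}{\mathrm{mst}}
\newcommand{\tsp}{\mathrm{tsp}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{A 1.497-Approximation for Metric 2-Connectivity
by Doubling Metric Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of connecting the points of an arbitrary finite metric by
a shortest network that survives the failure of any one link. Its approximation
ratio stood at $3/2$ for forty years and has since been lowered by about
$10^{-34}$. We give a randomized polynomial-time $1.497$-approximation. The
same ratio follows for the minimum 2-edge-connected spanning multisubgraph of a
weighted graph and for the minimum biconnected spanning subgraph of a metric.
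The main tool is a decomposition of any metric into pieces that are doubling at
all scales below a constant fraction of their diameter. On such a piece we can
solve a linear program whose variables are whole 2-edge-connected subnetworks,
and this program has a short rounding argument.
\end{abstract}

\section{Introduction}

\paragraph{Motivation}
A group of users of a large communication network wants a cheap subnetwork of
its own. Cygan, Kowalik, Mucha, Pilipczuk and Sankowski~\cite{ckmps} showed
that in a doubling metric a hierarchical decomposition nearly reproduces the
classical approximation ratios for several such problems, in time almost linear
in the size of the group. They hoped that the approach could be taken beyond
doubling metrics.

We take their tool to arbitrary metrics, where we use it to improve a classical
ratio itself. The problem we treat is the fault-tolerant form of connecting a
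group. A tree is broken by a single failure, and the first step towards
reliability is to ask for two edge-disjoint paths between any two users.

\paragraph{The Problem}
Let $(V,d)$ be a metric on $n$ points. A \emph{network} on $Y\subseteq V$ is a
2-edge-connected multigraph with vertex set $Y$. We write $d(F)$ for the total
length of a multigraph $F$, and $\opt(Y)$ for the least length of a network on
$Y$. The task is to find a short network on $V$.

Applied to a shortest-path metric, this is the minimum 2-edge-connected
spanning multisubgraph problem. For $n\ge 3$, a network in a metric can be
turned in polynomial time into a simple 2-vertex-connected graph that is no
longer~\cite{fj}. So the problem also covers metric biconnectivity.

Frederickson and J\'aJ\'a~\cite{fj} showed in 1982 that Christofides' algorithm
has ratio $3/2$ for this problem. Karlin, Klein and Oveis Gharan~\cite{kko2}
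lowered the ratio to $3/2-10^{-36}$. The best bound we know of is
$3/2-10^{-34}$, due to Gurvits, Klein and Leake~\cite{gkl}.

\paragraph{Our Results}
Our main result is the following.

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, for every metric $(V,d)$,
finds with high probability a network on $V$ of length at most
$1.497\,\opt(V)$.
\end{theorem}

The proof has three parts. First, we cut the metric, at a loss of $1+\eps$,
into pieces that are doubling below a constant fraction of their diameter
(Section~\ref{sec:decomp}). Second, we show that on such a piece polynomially
many subnetworks suffice to express a near-optimal solution, which gives a
strong relaxation (Section~\ref{sec:lp}). Third, we round the relaxation in two
ways (Section~\ref{sec:round}). One way saves on an optimal edge if its ends
often lie in a common subnetwork, and the other saves on the remaining edges.

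The exponent of the running time is a very large constant, so the result does
not give fast queries in the sense of~\cite{ckmps}. The guarantee is relative
to the optimum, and we obtain no new bound on the integrality gap of the
standard cut relaxation.

\paragraph{Related Work}
Our work touches the following topics.
\begin{itemize}
\item Special Cases --- ratio $4/3$ can be achieved for unweighted
graphs~\cite{sv} and relative to half-integral solutions of the cut
relaxation~\cite{cr,boyd}. Euclidean spaces of fixed dimension admit an
approximation scheme~\cite{cl}. We make no assumption on the metric.
\item Doubling Metrics --- Bartal, Gottlieb and Krauthgamer~\cite{bgk} split
dense balls off a doubling metric. We split them off an arbitrary one.
\item Random Spanning Trees --- our parity correction follows the plan
of~\cite{oss,kko1}. The stronger relaxation lets us do without their hierarchy
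of near-minimum cuts.
\item Hypergraphic Relaxations --- we sample and contract components as
in~\cite{bgrs}, with networks in place of Steiner trees.
\end{itemize}
Appendix~\ref{app:related} says in more detail which ideas are borrowed.

\section{Space decomposition}\label{sec:decomp}

Let $B_Y(y,t)$ be the closed ball of radius $t$ around $y$ in $Y$. Let
$\mst(Y)$ and $\tsp(Y)$ be the lengths of a minimum spanning tree and of a
shortest tour of $Y$. Then $\mst\le\opt\le\tsp\le 2\,\mst$, and $\tsp$ does not
grow when points are removed. A set is \emph{$u$-separated} if its pairwise
distances exceed $u$.

\begin{definition}
Let $q\ge 2$. A metric $Y$ is \emph{$(q,r)$-sparse} if $\tsp(B_Y(y,t))\le qt$
for all $y\in Y$ and $0<t\le r$. It is \emph{$q$-sparse} if this holds for all
$t>0$. It is \emph{$q$-tame} if it comes with a number $D$ such that its
diameter is at most $D$ and it is $(q,D/q)$-sparse.
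\end{definition}

Sparsity passes to subsets. In a $(q,r)$-sparse metric, a $u$-separated subset
of a ball of radius $t\le r$ has at most $\max\{1,qt/u\}$ points. In particular
a $q$-sparse metric has doubling constant at most $2q$. A tame metric may still
have unbounded dimension, but only at its largest few scales.

\begin{theorem}\label{thm:decomp}
For every $\eps>0$ there are a constant $q$ and a randomized polynomial-time
algorithm that, given a metric $(V,d)$, computes metrics $X_0,\dots,X_J$ with
the following properties.
\begin{enumerate}[{\bf(1)}]
\item {\bf Local sparsity:} Every $X_j$ is $q$-tame.
\item {\bf Gluing:} Given a network on each $X_j$, one can compute in
polynomial time a network on $V$ whose length is at most their total length.
\item {\bf Small total cost:} $\E\sum_j\opt(X_j)\le(1+\eps)\,\opt(V)$.
\end{enumerate}
\end{theorem}

The algorithm goes through the scales in increasing order. At each scale it
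picks well-separated centres of balls with long spanning trees, called
\emph{hubs}. It removes a neighbourhood of the hubs and leaves only the hubs
behind. The removed set becomes a piece, in which long distances are truncated
because every point is close to a hub. The construction and its analysis are in
Appendix~\ref{app:decomp}.

We also need the fact that sparse metrics are easy. It is proved in
Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:tw}
For fixed $q$ and $\eps>0$, every $q$-sparse metric has a $(1+\eps)$-spanner of
bounded treewidth, which can be computed in polynomial time.
\end{lemma}

\section{The relaxation and its columns}\label{sec:lp}

In this section and the next, $(X,d)$ is a metric with at least two points and
a fixed \emph{root} $o\in X$. We write $\delta(S)$ for the edges with exactly
one end in $S$.

\subsection{The linear program}

A \emph{column} is a network $P$ on a subset $V(P)$ of $X$. Let $\cP$ be a
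family of columns with weights $\lambda_P\ge0$. Let $\chi^P$ be the vector of
edge multiplicities of $P$, and put
\[
x=\sum_P\lambda_P\chi^P,\qquad
s(S)=\tfrac12\,x(\delta(S))-1,\qquad
w(S)=\sum_{P:\,S\subseteq V(P)}\lambda_P .
\]
We call $s(S)$ the \emph{slack} of $S$. For a partition $\Pi$ of $X$, let
$\Pi(P)$ be the number of parts that $P$ meets. The program $\mathrm{LP}(\cP)$
minimizes $d(x)=\sum_e d(e)x_e$ subject to
\begin{align}
\textstyle\sum_P\lambda_P\,(\Pi(P)-1)&\ge|\Pi|-1,\label{eq:part}\\
w(S)&\ge 1-2s(S),\label{eq:one}\\
w(L\cup R)&\ge 1-s(L)-s(R)-s(L\cup R).\label{eq:two}
\end{align}
Here $\Pi$ ranges over all partitions of $X$, and $S,L,R$ range over all
nonempty subsets of $X\setminus\{o\}$ with $L\cap R=\emptyset$. The last two
constraints say that a set with a small boundary often lies inside one column.

\begin{lemma}\label{lem:solve}
In a feasible solution $s(S)\ge0$ for all nonempty
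$S\subseteq X\setminus\{o\}$, and $s(S\cup S')\le s(S)+s(S')$ for any two such
sets that intersect. The program can be solved in time polynomial in the size
of $\cP$ and of the input.
\end{lemma}

\begin{proof}
By \eqref{eq:part}, the columns that cross a given cut have weight at least
$1$. Each of them crosses it at least twice, so $s(S)\ge0$. The second claim
follows from submodularity of cuts and $s(S\cap S')\ge0$.

We use the ellipsoid method. Separating \eqref{eq:part} means minimizing
$\sum_{B\in\Pi}(f(B)-1)$ over partitions, where $f(B)$ is the weight of the
columns meeting $B$. Since $f$ is submodular, this is the evaluation of a
Dilworth truncation, which takes polynomial time~\cite[Chapter~48]{schrijver}.
Once \eqref{eq:part} holds, a violated constraint \eqref{eq:one} or
\eqref{eq:two} involves only sets of slack below $1$. Their cuts have less than
twice the minimum cut value, so they can be listed in polynomial
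time~\cite{nni}.\qed
\end{proof}

Let $O$ be a network on $X$. A \emph{2-set} of $O$ is a subset of
$X\setminus\{o\}$ that is left by exactly two edges of $O$, its \emph{gates}.
We use three standard facts about 2-edge-connected graphs.
\begin{itemize}
\item A 2-set induces a connected subgraph.
\item If two 2-sets intersect or share a gate, their union is a 2-set. Hence
the maximal 2-sets are disjoint and no edge joins two of them.
\item The edges split into \emph{series classes}, and two edges form a cut if
and only if they are in the same class. A class can be numbered $e_1,\dots,e_k$
so that the following holds, where $S_{ij}$ is the 2-set with gates $e_i,e_j$.
For $i<j<l$, the set $S_{il}$ is the disjoint union of $S_{ij}$ and $S_{jl}$,
and $e_j$ joins these two sets.
\end{itemize}

\subsection{Extracting a small family of columns}

\begin{theorem}\label{thm:family}
Fix $q$ and $\eps>0$. Given a $q$-tame metric $X$, one can compute in
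polynomial time a family $\cP$ such that $\mathrm{LP}(\cP)$ has value at most
$(1+\eps)\,\opt(X)$.
\end{theorem}

The rest of this section proves the theorem, with $O(\eps)$ in place of
$\eps\le1$. We modify an optimal network $O$ step by step, cover it by columns,
and show that these columns have short descriptions. Put
$K=\lceil q^2/\eps\rceil$.

\subsubsection{Cells}
Let $r=D/(4q)$ and order a maximal $r$-separated set $Y\subseteq X$. For
$\beta\in[r,2r]$, put each point in the \emph{cell} of the first $y\in Y$
within distance $\beta$ of it. A cell $C$ has diameter at most $D/q$, so
$\tsp(C)\le D$ and $C$ is $q$-sparse. An edge is \emph{crossing} if its ends
are in different cells.

If $uv$ is crossing and $d(u,v)\le r$, then $\beta$ lies between $d(y,u)$ and
$d(y,v)$ for one of the at most $3q$ points $y\in Y\cap B_X(u,3r)$. So for a
uniform $\beta$, any edge $uv$ is crossing with probability at most
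$3q\,d(u,v)/r$. For some $\beta$, the number $m$ of crossing edges of $O$
therefore satisfies $m\le12q^2\opt(X)/D$, and
\begin{equation}\label{eq:m}
mD/K\le 12\,\eps\,\opt(X).
\end{equation}
Only polynomially many partitions arise as $\beta$ varies. We take the union of
the families built for all of them, so we may assume \eqref{eq:m}.

\subsubsection{Labels and portals}
A \emph{balanced labelling} assigns nonzero vectors of $\mathbb F_2^3$ to the
edges so that the labels at each vertex sum to zero. By Jaeger's 8-flow
theorem~\cite{jaeger}, every network has one. Conversely, a connected
multigraph with a balanced labelling is a network, because the labels across
any cut sum to zero. Fix a balanced labelling of $O$.

In each cell choose a maximal $(D/K)$-separated set of \emph{portals}. There
are at most $K$ of them. Replace each crossing edge $uv$ by the path
$u,u',v',v$, where $u'$ and $v'$ are the nearest portals in the cells of $u$
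and $v$. Give all its edges the label of $uv$. This costs at most $4mD/K$. Here
and below, loops are deleted.

Suppose that a portal $v$ has at least $15$ crossing edges. Three of them, say
$va,vb,vc$, have the same label. If two of $a,b,c$ are in the same component of
$O-v$, name them $a$ and $c$. In either case the component of $a$ has an edge
to $v$ other than $va$ and $vb$, since $O$ has no bridge. Replace $va$ and $vb$
by an edge $ab$ with their label. The graph stays connected and balanced, its
length does not grow, and it has fewer crossing edges. Repeating this, we may
assume that each cell has at most $14K$ crossing edges.

\subsubsection{Canonical cells}
The \emph{type} of a cell $C$ consists of two items:
\begin{enumerate}
\item a list that gives, for each crossing edge at $C$, its end in $C$ and its
label;
\item the partition of these ends by the components that remain when the edges
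inside $C$ are deleted from $O$.
\end{enumerate}
Each cell has a bounded number of possible types. A \emph{filling} of a type is
a labelled multigraph on $C$ that is balanced together with the listed labels,
and that becomes connected when each part of the partition is contracted.
Replacing the edges inside $C$ by any filling of its type leaves $O$ connected
and balanced.

Take the spanner of $C$ from Lemma~\ref{lem:tw}. Any filling can be routed
through the spanner, keeping the labels, at a loss of a factor $1+\eps$. Two
copies of each spanner edge suffice: parallel copies can be replaced by one
copy if their labels have a nonzero sum, and by two equally labelled copies
otherwise. A shortest filling of this form can be found in polynomial time by
dynamic programming on a tree decomposition~\cite{als}. Fix one for each cell
and each type that has a filling, and call it \emph{canonical}.

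Going through the cells one at a time, we replace the inside of each by the
canonical filling of its current type. The length of $O$ grows by a factor of
at most $1+\eps$.

\subsubsection{Bounding the 2-sets}
While some 2-set contains at least $K$ crossing edges, choose an
inclusion-minimal one. \emph{Mark} the inner ends of its gates and join each of
them to $o$ by two equally labelled \emph{root edges}. Root edges do not count
as crossing.

A set chosen later contains no marked vertex, is connected, and was already a
2-set before. If it met an earlier chosen set $S$, it would be a proper subset
of $S$, contradicting minimality. So the chosen sets are disjoint. There are at
most $m/K$ of them, and the root edges cost at most $4mD/K$. A chosen set that
meets a cell contains one of its portals, so each cell has at most $2K$ marked
vertices. At the end, every 2-set contains fewer than $K$ crossing edges and
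meets at most $K$ cells.

\subsubsection{The columns}
Let $h$ be one of the seven nonzero linear functionals on $\mathbb F_2^3$. The
edges on whose label $h$ is $1$ form a subgraph with even degrees. Pair up its
edges at every vertex. Pair a root edge with its twin, and pair the others by a
rule that depends only on $h$, the cell, and the type used to fill it. This
splits the subgraph into closed trails. Over all $h$, each edge of $O$ lies in
exactly four trails.

Discard the trails that lie inside a 2-set. Call a vertex \emph{free} if it is
in no 2-set. Each remaining trail is a sequence of steps between free vertices.
A step is a single edge or a passage through a maximal 2-set, so it has at most
$K+1$ crossing edges. Cut each trail that has at least $3K$ crossing edges, at
free vertices, into \emph{segments} with at least $K$ and fewer than $3K$
crossing edges. Every other trail is a segment by itself.

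Turn each segment into a column as follows. Add all edges inside the maximal
2-sets through which it passes. If its trail was cut, also join its two ends to
$o$ by new edges. The result is connected and has no bridge. Indeed, an edge
inside a 2-set lies on a cycle of $O$, and if that cycle leaves the set, it
does so through the two gates, which the rest of the column joins.

Give every column weight $1/4$. Each edge of $O$ lies in exactly four columns.
At most $4m/K$ segments come from cutting. Hence $x\ge\chi^O$ and,
by~\eqref{eq:m},
\[
d(x)\le d(O)+2mD/K\le(1+O(\eps))\,\opt(X).
\]

We check feasibility. For \eqref{eq:part}, contract the parts of $\Pi$ and take
a spanning tree in what remains of $O$. It has $|\Pi|-1$ edges, each covered
with weight $1$, and a column $P$ contains at most $\Pi(P)-1$ of them.

If $S$ is a 2-set then $w(S)\ge1$, and otherwise $s(S)\ge1/2$. This gives
\eqref{eq:one}. It also gives \eqref{eq:two} when $L\cup R$ is a 2-set. If
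$L\cup R$ is not a 2-set, the numbers of edges of $O$ leaving $L$, $R$ and
$L\cup R$ sum to at least $7$. This sum is even, so it is at least $8$, and the
right side of \eqref{eq:two} is at most $0$.

\subsubsection{Listing the columns}
We put all doubled edges into $\cP$, which accounts for the root edges. Any
other segment meets at most $3K$ cells. A maximal 2-set through which it passes
either lies in one of these cells or contains one of their portals. So the
segment and these 2-sets lie in a collection of at most $3K+3K^3$ cells.

Suppose that we know these cells, their types, their marked vertices, and which
listed ends are joined by crossing edges. Then we know the graph obtained from
$O$ by merging all other cells into $o$. Its 2-sets are exactly the 2-sets of
$O$ inside the collection. Given also $h$, the first and last edge of the
segment with their directions, and whether the trail was cut, we can rebuild
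the column.

These data have polynomially many possible values. We try all of them and put
into $\cP$ every resulting multigraph that is a network. This proves
Theorem~\ref{thm:family}.\qed

\section{Rounding and the application in approximation}\label{sec:round}

\begin{theorem}\label{thm:round}
Given a feasible solution of $\mathrm{LP}(\cP)$ in any metric $X$, one can
compute in randomized polynomial time a network on $X$ of expected length at
most $1.49694\max\{d(x),\opt(X)\}$.
\end{theorem}

From now on $O$ is an optimal network on $X$. It is used only in the analysis.
For an edge $e=uv$ of $O$ put
\[
a_e=\min\{1,\,w(\{u,v\})\}.
\]
Both roundings end with a \emph{parity correction}: to a connected multigraph
$T$ we add a shortest edge set that makes all degrees even. The result is a
network. By the theorem of Edmonds and Johnson~\cite{ej}, the correction can be
found in polynomial time, and its length is at most $d(z)$ for every $z\ge0$
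such that $z(\delta(S))\ge1$ whenever $|T\cap\delta(S)|$ is odd. We call such
sets $S$ \emph{odd}, and all others \emph{even}.

\subsection{Contracting random columns}

Let $\tau=0.08$. Buy each column $P$ independently with probability
$\min\{1,\tau\lambda_P\}$ and contract the bought columns. In the contracted
graph, take a minimum spanning tree and its parity correction. Together with
the bought columns this is a network $F_1$ on $X$.

\begin{lemma}\label{lem:first}
$\displaystyle \E\,d(F_1)\le\tau\,d(x)+\bigl(e^{-\tau}+\tfrac12\bigr)d(O)
-0.0384\sum_{e\in O}a_e\,d(e)$.
\end{lemma}

\begin{proof}
The bought columns cost at most $\tau\,d(x)$ in expectation. The two remaining
bounds only improve when more columns are contracted. So we may assume that $P$
arrives at Poisson rate $\lambda_P$ and is contracted if it arrives by time
$\tau$.

Fix $t>0$. Let $\Pi$ be the partition into components of the graph formed by
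the edges of length at most $t$ and the columns that have arrived. By
\eqref{eq:part}, the quantity $|\Pi|-1$ decreases at expected rate at least
$|\Pi|-1$. So by time $\tau$ its expectation has shrunk by a factor
$e^{-\tau}$. Its integral over $t$ is the length of the minimum spanning tree.
The expected length of that tree is therefore at most
$e^{-\tau}\mst(X)\le e^{-\tau}d(O)$.

For the correction, put $1/2$ on each edge of $O$ that does not become a loop.
An edge $e$ becomes a loop with probability at least $1-e^{-\tau a_e}$. By
concavity,
$\frac12(1-e^{-\tau a_e})\ge\frac12(1-e^{-\tau})a_e\ge0.0384\,a_e$.\qed
\end{proof}

\subsection{A random tree with a cheaper parity correction}

Let $\zeta=10^{-5}$. By \eqref{eq:part}, the edges between the parts of any
partition $\Pi$ have $x$-weight at least $|\Pi|-1$. So $x$ dominates a point
$y$ of the spanning tree polytope, which can be found in polynomial
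time~\cite{schrijver}. We use two known results on trees drawn with probability
proportional to a product of edge weights.
\begin{itemize}
\item One can compute in polynomial time weights for which each edge $e$ is in
the tree with probability at most $(1+\zeta)y_e$~\cite{agmos}.
\item The number of tree edges in any fixed edge set is distributed as a sum of
independent Bernoulli variables~\cite{bp,hkpv}.
\end{itemize}
Draw such a tree. Add copies of edges independently, so that the expected
multiplicity of each edge $e$ is exactly $(1+\zeta)x_e$. Call the result $T$,
and let $F_2$ be $T$ together with its parity correction.

For a nonempty $S\subseteq X\setminus\{o\}$ put
$b(S)=\E(-1)^{|T\cap\delta(S)|}$. The mean of $|T\cap\delta(S)|$ is
$\mu(S)=(1+\zeta)(2+2s(S))$.

\begin{lemma}\label{lem:parity}
If $\mu(S)$ is at distance at least $u$ from every odd integer, then
$b(S)\ge-e^{-2u}$. If $s(S)\le1/12$, then $b(S)\ge-e^{-2-4s(S)}$.
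\end{lemma}

\begin{proof}
Write $|T\cap\delta(S)|$ as a sum of independent Bernoulli variables with means
$p_i$, so that $b(S)=\prod_i(1-2p_i)$. We may assume $b(S)<0$. Then the number
$j$ of means above $1/2$ is odd. With $u_i=\min\{p_i,1-p_i\}$,
\[
|b(S)|=\prod_i(1-2u_i)\le e^{-2\sum_iu_i}\le e^{-2|\mu(S)-j|}.
\]
This gives the first claim, and also the second if $j=1$. Now let
$s(S)\le1/12$ and $j\ge3$. Since $T$ is connected, one mean equals $1$. The
others sum to less than $1.17$, and two of them, $p$ and $p'$, exceed $1/2$.
Hence $|b(S)|\le(2p-1)(2p'-1)\le0.17^2<e^{-7/3}$.\qed
\end{proof}

We now build a fractional parity correction. A 2-set of $O$ is \emph{narrow} if
its slack is at most $1/6$, and \emph{tight} if its slack is at most $1/12$. An
edge $e_j$ of a series class is \emph{inner} if $S_{il}$ is narrow for some
$i<j<l$. All other edges of $O$ are \emph{outer}. The \emph{sides} of an outer
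edge $e_j$ are the largest narrow set $S_{ij}$ with $i<j$ and the largest
narrow set $S_{jl}$ with $l>j$, as far as they exist.

Each narrow set that is not tight picks one of its gates by an independent fair
coin. An outer edge is \emph{eligible} if each of its tight sides is even and
each of its other sides has picked it. Using further independent coins,
\emph{select} some eligible edges, so that each outer edge $e$ is selected with
probability exactly $\min\{0.135,\Pr[e\text{ is eligible}]\}$.

For an outer edge $e$, let $\xi_e=1$ if $e$ is selected and $\xi_e=0$
otherwise. For an inner edge $e$, let
\[
\xi_e=-\sum_S\,(1-12s(S)),
\]
where the sum is over the tight sets $S$ whose gates are $e$ and a selected
edge. Put
\[
z=\frac13\,x+\sum_{e\in O}\Bigl(\frac16-\frac{\xi_e}{18}\Bigr)\chi^e .
\]

\begin{lemma}\label{lem:feasible}
We have $z\ge0$, and $z(\delta(S))\ge1$ for every odd set $S$.
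\end{lemma}

\begin{proof}
Since $\xi_e\le1$, each edge of $O$ has coefficient at least $1/9$. We may
assume $o\notin S$. If at least three edges of $O$ leave $S$, then
$z(\delta(S))\ge\frac23+\frac39=1$.

Otherwise $S$ is a 2-set with gates $e,f$, and
$z(\delta(S))=1+\frac1{18}(12s(S)-\xi_e-\xi_f)$. We need
$\xi_e+\xi_f\le12s(S)$. This is clear if $S$ is not narrow or if no gate is
selected. So let $S$ be narrow and let $e$ be selected.

If $f$ is inner, then $\xi_f\le\min\{0,12s(S)-1\}$, which suffices. If $f$ is
outer, then $S$ is a side of both $e$ and $f$, because a larger narrow set
would make one of them inner. As $S$ is odd and $e$ is eligible, $S$ is not
tight and has picked $e$. Thus $\xi_e+\xi_f=1<12s(S)$.\qed
\end{proof}

The next lemma shows that the two roundings complement each other on every
edge.

\begin{lemma}\label{lem:edge}
Every edge $e$ of $O$ satisfies $\E\,\xi_e+0.49\,a_e\ge0.135$.
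\end{lemma}

\begin{proof}
\emph{Inner edges.} Let $e=e_j$ lie inside the narrow set $I$ of its class. By
\eqref{eq:one}, $a_e\ge2/3$. All edges of the class strictly between the gates
of a narrow set are inner. So on each side of $e$ at most one tight set has $e$
and an outer edge as its gates. If there is at most one such set in total, then
\[
\E\,\xi_e+0.49\,a_e\ge-0.135+0.49\cdot\tfrac23>0.135 .
\]
Otherwise let $L=S_{ij}$ and $R=S_{jl}$ be the two sets, and let
$\sigma=s(L)+s(R)$. The set $I$ meets both. It lies in their union, because
$e_i$ and $e_l$ are outer. Lemma~\ref{lem:solve} gives
$s(L\cup R)\le\frac16+\sigma$, and \eqref{eq:two} gives
$a_e\ge\frac56-2\sigma$. Hence
\[
\E\,\xi_e+0.49\,a_e\ge-0.135\,(2-12\sigma)+0.49\,(\tfrac56-2\sigma)
>0.138+0.64\,\sigma .
\]

\emph{Outer edges.} It suffices to show
$\Pr[e\text{ is eligible}]+0.49\,a_e\ge0.135$. If $e$ has no tight side, it is
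eligible with probability at least $1/4$. If it has one, the probability is at
least $\frac14(1-e^{-2})>0.2$ by Lemma~\ref{lem:parity}. If $a_e\ge0.276$, then
$0.49\,a_e>0.135$.

It remains to treat two tight sides $L,R$ with $a=a_e<0.276$. Let
$\sigma=s(L)+s(R)$. By \eqref{eq:two} and subadditivity of cuts,
\[
1-\sigma-a\le s(L\cup R)\le1+\sigma .
\]
So $\mu(L\cup R)$ is at distance at least $1-2\sigma-2a-5\zeta$ from every odd
integer. The parity of $L\cup R$ is the sum of the parities of $L$ and $R$.
Lemma~\ref{lem:parity} therefore gives
\begin{align*}
\Pr[L,R\text{ are even}]&=\tfrac14\bigl(1+b(L)+b(R)+b(L\cup R)\bigr)\\
&\ge\tfrac14\bigl(1-e^{-2-4s(L)}-e^{-2-4s(R)}-e^{-2+4\sigma+4a+10\zeta}\bigr).
\end{align*}
The last expression decreases in $s(L)$ and in $s(R)$. Setting both to $1/12$
shows that it is at least
\[
\varphi(a)=\tfrac14\bigl(1-2e^{-7/3}-e^{4a-4/3+10\zeta}\bigr).
\]
The function $\varphi(a)+0.49a$ is concave. Since $\varphi(0)>0.1356$ and
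$\varphi(0.276)>0$, it exceeds $0.135$ at both ends of $[0,0.276]$, and hence
on the whole interval.\qed
\end{proof}

\subsection{The approximation algorithm}

\begin{proof}[of Theorem~\ref{thm:round}]
Return the shorter of $F_1$ and $F_2$. Let $M=\max\{d(x),d(O)\}$. By
Lemma~\ref{lem:feasible},
\[
\E\,d(F_2)\le\bigl(\tfrac43+\zeta\bigr)d(x)+\tfrac16\,d(O)
-\tfrac1{18}\sum_{e\in O}d(e)\,\E\,\xi_e .
\]
Add $7/12$ of this bound to $5/12$ of the bound in Lemma~\ref{lem:first}. By
Lemma~\ref{lem:edge}, the multiple of $d(e)$ that is subtracted is
\[
\tfrac7{216}\,\E\,\xi_e+0.016\,a_e\ge\tfrac7{216}\,(\E\,\xi_e+0.49\,a_e)
\ge0.004375 .
\]
The total coefficients of $d(x)$ and $d(O)$ remain positive, so both lengths
can be replaced by $M$. As $\tau+e^{-\tau}<1.00312$, the expected length is at
most
\[
\bigl(\tfrac7{12}(1.5+\zeta)+\tfrac5{12}\cdot1.50312-0.004375\bigr)M
\le1.49694\,M .
\]
\qed
\end{proof}

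\begin{proof}[of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:decomp} with $\eps=10^{-6}$. For each piece with at
least two points, compute the family of Theorem~\ref{thm:family}, solve the
program by Lemma~\ref{lem:solve}, and round by Theorem~\ref{thm:round}. Glue
the resulting networks. The expected length is at most
$1.49694(1+\eps)^2\opt(V)\le1.49695\,\opt(V)$. By Markov's inequality, one run
has length at most $1.497\,\opt(V)$ with probability at least $10^{-5}$. The
best of $O(n)$ runs does so with probability at least $1-2^{-n}$.\qed
\end{proof}

\appendix

\section{Related Work}\label{app:related}

\paragraph{Doubling Metrics}
Measuring sparsity by spanning trees of balls, and splitting off dense balls
from the smallest scale upwards, are ideas of~\cite{bgk}. There the doubling
property of the input pays for the cut. Our input has no such property. We
remove all dense balls of one scale together and pay for the cut by
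Lemma~\ref{lem:packing}, which is close in spirit to estimates for the
analyst's travelling salesman problem~\cite{schul}. Portals go back to
Arora~\cite{arora}. Lemma~\ref{lem:tw} combines the light spanners of
Gottlieb~\cite{gottlieb}, who also used them on sparse instances, with an
observation of Filtser and Solomon~\cite{fs} about greedy spanners.

\paragraph{Random Spanning Trees}
Lowering the parity correction on edges whose near-minimum cuts are even, and
estimating parities through Bernoulli sums, come from~\cite{oss,kko1}. So does
the use of edges of the unknown optimum to repair violated cuts~\cite{kko1}. In
those papers the hard cases are edges deep inside near-minimum cuts and edges
of weight close to $1/2$. Constraints \eqref{eq:one} and \eqref{eq:two} pass
both cases to the contraction algorithm.

\paragraph{Hypergraphic Relaxations}
Constraint \eqref{eq:part} is the partition constraint of the hypergraphic
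Steiner tree relaxations~\cite{ckp}. The exponential decay of the spanning tree
in Lemma~\ref{lem:first} is the argument of~\cite{bgrs}.

\section{Space decomposition --- precise definitions and proofs}
\label{app:decomp}

\subsection{Construction}

Let $\Lambda\ge e^{120}$ be a large integer depending on $\eps$, and let
$q=2\Lambda^3$. Choose $r_{-1}>0$ below the smallest distance in $V$, and put
\[
r_j=\Lambda r_{j-1},\qquad R_j=4\Lambda r_j,\qquad\eta_j=r_j/q .
\]
Let $J$ be the first index for which $r_{J-1}$ is at least the diameter of $V$.
It is polynomial in the input size. Start with $V_0=V$, and for
$j=0,\dots,J-1$ do the following.
\begin{enumerate}
\item Call $y\in V_j$ \emph{dense} if $\mst(B_{V_j}(y,r_j))>\Lambda^2r_j$. Let
the set $H_j$ of \emph{hubs} be a maximal $4r_j$-separated set of dense points.
\item Draw $\rho_j\in[4r_j,R_j]$ with density $1/(\rho\ln\Lambda)$.
\item Let $X_j=\{v\in V_j: d(v,H_j)\le\rho_j\}$, with the metric
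$d_j=\min\{d,2\rho_j\}$. If there are no hubs, $X_j$ is empty.
\item Let $V_{j+1}=(V_j\setminus X_j)\cup H_j$.
\end{enumerate}
Finally let $X_J=V_J$ with the metric $d$. For $j<J$, the value $\opt(X_j)$
refers to $d_j$, and $h(u)$ denotes a hub nearest to $u\in X_j$.

\begin{lemma}\label{lem:sparse}
$V_j$ is $(q,r_{j-1})$-sparse, and every $X_j$ is $q$-tame.
\end{lemma}

\begin{proof}
The first claim is trivial for $j=0$. Assume it for $j$, and let
$y\in V_{j+1}$ and $r_{j-1}<t\le r_j$. All dense points lie in $X_j$. So if $y$
is dense then it is a hub, and its ball of radius $t$ in $V_{j+1}$ is a single
point. Otherwise that ball has a tour of length at most $2\Lambda^2r_j\le qt$.
Smaller radii are covered by the induction hypothesis.

For $j<J$ take $D=2\rho_j$. Then $D/q\le r_{j-1}$, and the truncation does not
affect balls of radius at most $D/q$. The last piece is $q$-sparse and hence
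$q$-tame.\qed
\end{proof}

\begin{lemma}\label{lem:glue}
A network on $(X_j,d_j)$ and a network on $V_{j+1}$ can be combined into a
network on $V_j$ whose length is at most their total length.
\end{lemma}

\begin{proof}
In the first network, replace each edge $uv$ with $d(u,v)>2\rho_j$ by the edges
$uh(u)$ and $vh(v)$. Their total length is at most $2\rho_j=d_j(u,v)$. Add the
second network. Contracting the second network to a point gives the first
network with some edges subdivided and some vertices identified. This graph is
2-edge-connected, and hence so is the union.\qed
\end{proof}

\subsection{Analysis}

We first show that the hubs are cheap compared with their piece.

\begin{lemma}\label{lem:hubs}
$R_j|H_j|\le8\,\opt(X_j)/\Lambda$.
\end{lemma}

\begin{proof}
The balls $B_{V_j}(h,r_j)$ for $h\in H_j$ lie in $X_j$. In $d_j$ they have
diameters at most $2r_j$ and mutual distances at least $2r_j$. Shortcut a tour
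of $X_j$ to their union. Redirect each edge that leaves a ball to the next
point of the tour in the same ball. No edge gets longer, and we obtain a tour
of each ball. Hence $2\,\opt(X_j)\ge\tsp(X_j)\ge\Lambda^2r_j|H_j|$.\qed
\end{proof}

Let $N_j$ be a maximal $\eta_j$-separated subset of
$\{v\in V_j:d(v,H_j)\le R_j\}$, chosen before $\rho_j$ is drawn. The next lemma
bounds these sets over all scales at once.

\begin{lemma}\label{lem:packing}
$\sum_j\eta_j|N_j|\le40\,\opt(V)+25\sum_jR_j|H_j|$.
\end{lemma}

\begin{proof}
A round with $|N_j|\le1$ contributes at most $R_j|H_j|$. For the other rounds,
we treat each residue class modulo $5$ separately. Within a class,
$R_i\le8\eta_j/\Lambda$ whenever $i<j$.

Embed $V$ isometrically in a normed space and draw a shortest tour as a
polygonal curve, of length at most $2\,\opt(V)$. An \emph{item} is either a
point of the curve, created before all rounds, or a pair $(h,i)$ with
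$h\in H_i$, located at $h$ and created in round $i$ of the class. An item is
\emph{absorbed} in the first round $j$ of the class after its creation in which
it lies within $2R_j$ of $H_j$. So each item is absorbed at most once.

Let $|N_j|\ge2$, $y\in N_j$ and $0<t<\eta_j/4$. The curve has a point $p$ at
distance $t$ from $y$. Start with the item $p$. While the current item is
absorbed in a round $i<j$, replace it by an item $(h,i)$ within $2R_i$ of it.
The rounds increase, so the process ends either at $p$ itself or at an item
$(h,i)$ with $\|h-p\|\le3R_i<\eta_j/4$. The final item lies within $\eta_j/2$
of $y$, hence within $2R_j$ of $H_j$. It is therefore absorbed in round $j$.

The values of $t$ that lead to a given item $(h,i)$ lie in an interval of
length $6R_i$. The values for which the process ends at $p$ have measure at
most the length of the part of the curve that is absorbed in round $j$ within
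$\eta_j/2$ of $y$. The balls of radius $\eta_j/2$ around the points of $N_j$
are disjoint. Summing over $y$ and over the rounds of the class with
$|N_j|\ge2$,
\[
\tfrac14\sum_j\eta_j|N_j|\le2\,\opt(V)+6\sum_{i\text{ in the class}}R_i|H_i| .
\]
Adding the five classes proves the lemma.\qed
\end{proof}

Long edges pay for being cut through a small surcharge. Put
$\kappa=12/\ln\Lambda$ and
\[
g_i(\ell)=\min\{\max\{2\ell-\eta_i,0\},R_i\},\qquad
f_j(\ell)=\ell+\kappa\sum_{i=j}^{J-1}g_i(\ell).
\]
The function $g_i$ is constant outside $[\eta_i/2,R_i]$. Any number lies in at
most five of these intervals, because $2R_i/\eta_i=16\Lambda^4<\Lambda^5$. So
$f_j$ is increasing and Lipschitz with constant $1+10\kappa\le2$, and
$f_j(0)=0$. Let $\Psi_j$ be the least cost of a network on $V_j$ when an edge
of length $\ell$ costs $f_j(\ell)$. Then $\Psi_0\le(1+10\kappa)\,\opt(V)$ and
$\Psi_J=\opt(X_J)$.

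\begin{lemma}\label{lem:split}
Conditioned on the rounds before $j$,
\[
\E\,[\Psi_{j+1}+\opt(X_j)]\le\Psi_j+6\kappa\,\eta_j|N_j|+16R_j|H_j| .
\]
\end{lemma}

\begin{proof}
We drop the index $j$ from $X,H,N,\rho,\eta,r,R$. If $H=\emptyset$, then
$V_{j+1}=V_j$ and $f_{j+1}\le f_j$, so assume $H\ne\emptyset$. Let $F$ attain
$\Psi_j$, and let $\Gamma=\sum_{e\in F}g_j(d(e))$. Under $f_{j+1}$, which we
use from now on, $F$ costs $\Psi_j-\kappa\Gamma$. We repeatedly use that for
every interval $I$,
\begin{equation}\label{eq:rho}
\E\bigl[\rho\cdot\mathbf 1[\rho\in I]\bigr]\le\min\{|I|,R\}/\ln\Lambda .
\end{equation}

\emph{Removing short edges across the boundary.} Let $N'$ consist of the points
$y\in N$ with $|d(y,H)-\rho|\le2\eta$. An edge of length at most $\eta$ with
exactly one end in $X$ has both ends in $B_{V_j}(y,2\eta)$ for some $y\in N'$.
By Lemma~\ref{lem:sparse}, the parts of this ball inside and outside $X$ each
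have a spanning tree of length at most $2q\eta=2r$. Join the two trees by one
edge if both exist, and add two copies of the resulting tree to $F$. This costs
at most $20r\le5\rho$ for each $y\in N'$.

Each of these balls is now 2-edge-connected by the new edges alone. So we can
delete the old edges of length at most $\eta$ with exactly one end in $X$, and
still have a network.

Call an edge \emph{broken} if it has exactly one end in $X$, or if it has both
ends in $X$ and is longer than $2\rho$. The number $k$ of broken edges is at
most $k_0+2|N'|$, where $k_0$ counts the broken old edges. All of these old
edges are longer than $\eta$.

\emph{The inside.} Identify all of $V_j\setminus X$ with one point of $X$. This
gives a network on $X$. Its $d_j$-length is at most the length of the unbroken
edges inside $X$, plus $2\rho k$.

\emph{The outside.} Instead, identify each $u\in X$ with $h(u)$. This gives a
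network on $V_{j+1}$, in which each broken edge costs at most $4\rho$ more than
before. The unbroken edges inside $X$ become loops or edges of length at most
$4\rho$ between hubs. Replace all of them by a doubled spanning forest of the
graph they form. This costs at most $16\rho|H|$.

Altogether,
\[
\Psi_{j+1}+\opt(X)\le\Psi_j-\kappa\Gamma+6\rho k_0+17\rho|N'|+16R|H| .
\]
An old edge of length $\ell>\eta$ is broken only if $\rho$ lies in one of two
intervals of length at most $\ell$. Also $g_j(\ell)\ge\min\{\ell,R\}$. So
\eqref{eq:rho} gives $\E[6\rho k_0]\le12\Gamma/\ln\Lambda=\kappa\Gamma$. It
also gives $\E[17\rho|N'|]\le68\eta|N|/\ln\Lambda\le6\kappa\eta|N|$.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:decomp}]
Properties (1) and (2) follow from Lemmas~\ref{lem:sparse} and~\ref{lem:glue}.
Let $\Sigma=\E\sum_{j\le J}\opt(X_j)$. Sum Lemma~\ref{lem:split} over $j$, and
apply Lemmas~\ref{lem:packing} and~\ref{lem:hubs}. We get
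\[
\Sigma\le(1+250\kappa)\,\opt(V)+(150\kappa+16)\cdot\frac{8\Sigma}{\Lambda}.
\]
For large $\Lambda$ this is property (3). Sampling the radii to polynomially
many bits changes the bounds by an arbitrarily small amount.\qed
\end{proof}

\section{Omitted Proofs}\label{app:omitted}

\begin{proof}[of Lemma~\ref{lem:tw}]
Let $C$ be $q$-sparse, so that its doubling constant is at most $2q$. Assume
$\eps\le1$. It suffices to obtain stretch $(1+\eps)^2$. Constants below depend
on $q$ and $\eps$.

Take nested sets $Y_i$, where $Y_i=C$ for small $i$ and $Y_i$ is a maximal
$2^i$-separated subset of $Y_{i-1}$. Join any two points of $Y_i$ at distance
at most $c2^i$. For a suitable $c=O(1/\eps)$ this graph is a
$(1+\eps)$-spanner~\cite{cgmz}. Scan its edges by increasing length. Keep an
edge $uv$ unless the edges kept so far contain a path from $u$ to $v$ of length
at most $(1+\eps)d(u,v)$. The resulting graph $G$ has stretch $(1+\eps)^2$.

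For each edge $uv$ of $G$, every other path from $u$ to $v$ in $G$ is longer
than $(1+\eps)d(u,v)$. Otherwise the last edge kept on the resulting cycle
would have been rejected.

We claim that the edges of $G$ inside a ball $B$ of radius $t$ have total
length $O(t)$. The shortest-path metric of $G$, restricted to $B$, is
$4q$-sparse and has a spanning tree of length $O(t)$. Every doubling metric has
a $(1+\eps)$-spanner whose length is within a constant factor of its minimum
spanning tree~\cite{gottlieb}. Take such a spanner for $B$ and expand its edges
into shortest paths of $G$. Their union has length $O(t)$. By the previous
paragraph, it contains every edge of $G$ inside $B$. This proves the claim.

Now let $W\subseteq C$ with $|W|>8q^2$. Let $B_C(v,t)$ be a ball of least
radius that contains at least $|W|/(8q^2)$ points of $W$. Then $t>0$. The ball
$B_C(v,2t)$ is covered by at most $4q^2$ balls of radius $t/2$, so it contains
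at most half of $W$.

By the claim applied to $B_C(v,3t)$ and averaging, there is $t'\in[t,2t]$ such
that only $O(1)$ edges of length at most $t$ leave $B_C(v,t')$. The ends of the
edges longer than $t$ all lie in one set $Y_i$ with $2^i>t/c$, so only $O(1)$
of them are in $B_C(v,2t)$. Thus deleting $O(1)$ vertices separates $B_C(v,t')$
from the rest. Each remaining component has at most $(1-1/(8q^2))|W|$ points of
$W$. A graph with such separators for all sets $W$ has bounded
treewidth~\cite{reed}.\qed
\end{proof}

\end{document}
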